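\documentclass{amsart}
\usepackage{amssymb}
\newcommand\Real{\mathbb{R}}
\newcommand\Dom{\mathcal{D}}
\newcommand\Hil{\mathcal{H}}
\newcommand\Sch{\mathcal{S}}
\newcommand\Cinf{C^{\infty}}
\newcommand\one{\mathbf{1}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\supp{\operatorname{supp}}
\newcommand\slim{\operatornamewithlimits{s-lim}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Dispersive many-body scattering]
{Asymptotic completeness in dispersive many-body scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for many-body Hamiltonians
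$H=\omega(D)+\sum_a V_a$ whose kinetic energy $\omega$ is strictly convex, but
not necessarily quadratic, at all energies below those of the bound states of
the proper subsystems. The number of particles, the dimension and the strength
of the interactions are arbitrary, and the potentials need only be bounded and
short-range. In particular, the wave operators of $N$ relativistic particles
with repulsive short-range pair interactions are unitary. The proof uses Vasy's
method of commutator estimates along broken bicharacteristics, with an escape
function built from the Legendre transform of $\omega$.
\end{abstract}

\maketitle

\section{Introduction}
This paper proves asymptotic completeness for many-body Hamiltonians
$H=\omega(D)+V$ with strictly convex kinetic energy $\omega$, in the range of
energies in which no proper subsystem has a bound state. The main example is the
Hamiltonian of $N$ relativistic particles,
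\begin{equation}\label{eq:rel}
H=\sum_{j=1}^N\sqrt{|D_{x_j}|^2+m_j^2}+\sum_{i<j}V_{ij}(x_i-x_j)
\quad\text{on}\ L^2(\Real^{dN}),\qquad m_j>0.
\end{equation}
When $\omega$ is a quadratic form, completeness for short-range potentials is the
theorem of Sigal and Soffer \cite{SS}. Other proofs are due to Graf \cite{Graf}
and Yafaev \cite{Yaf}, and Derezi\'nski \cite{DerLR} treated long-range
potentials. These arguments depend on $\omega$ being quadratic, and the problem
for other kinetic energies, called dispersive, has remained open; see
\cite{Sof, SW}. Mourre estimates for some dispersive systems were obtained by
Derezi\'nski \cite{DerM} and G\'erard \cite{Ger}. Completeness was proved by
Zieli\'nski \cite{Zie} for a charge transfer model and by Breeling and Soffer
\cite{BS} for a three-body model at negative energies. Soffer and Wu \cite{SW}
proved it for three particles in $\Real^3$ with potentials $O(|x|^{-5})$, under
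spectral and decay assumptions on the pairs which exclude threshold resonances.
For general $N$ and $\omega$, the only method we know of in the literature is that of Iorio and
O'Carroll \cite{IOC}, which requires weak potentials and $d\geq3$. Here $N$, $d$
and the size of the potentials are unrestricted, and resonances are allowed.

The assumption on bound states is a real restriction. A bound cluster has a
dispersion relation of its own, which depends on the potentials, and in its
presence the monotonicity behind our proof is lost. What we settle is therefore
the single-channel problem. We make no claim at energies at which a bound channel
is open, and our result does not contain the three-body theorems just quoted,
which allow such channels.

We now describe the setting, using the notation of \cite{Vasy}. Let $X$ be a
Euclidean space of dimension $n\geq1$, identified with its dual. Let $\{X_a\}$ be
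a finite family of subspaces, closed under intersection, which contains $X_0=X$
and $X_1=\{0\}$. Put $X^a=X_a^\perp$, write $x=x_a+x^a$ and
$D=-i\nabla=D_a+D^a$ accordingly, and let $b\leq a$ mean $X^b\subset X^a$. We
consider
\begin{equation}
H=H_0+V,\qquad H_0=\omega(D),\qquad V=\sum_{a\neq0}V_a(x^a).
\end{equation}
The kinetic energy is real and smooth, and we require
\begin{equation}\label{eq:omega}
\omega(\xi)\geq c|\xi|-C\ \text{for some}\ c>0,\qquad
\partial^\alpha\omega\ \text{is bounded for}\ |\alpha|\geq2.
\end{equation}
The potentials are real, measurable, bounded and short-range, in the sense that
\begin{equation}\label{eq:short}
\int_0^\infty v(r)\,dr<\infty,\qquad
v(r)=\max_{a\neq 0}\sup_{|x^a|\geq r}|V_a(x^a)|.
\end{equation}
Thus $H$ is self-adjoint on the domain $\Dom$ of $H_0$. Let $P_c$ denote the
projection to its continuous subspace.

The cluster Hamiltonian $H_a=H_0+V^a$, $V^a=\sum_{0\neq b\leq a}V_b$, commutes
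with $D_a$. It is the direct integral over $\xi_a\in X_a$ of the subsystem
Hamiltonians
\begin{equation}
h_a(\xi_a)=\omega(\xi_a+D^a)+V^a\quad\text{on}\ L^2(X^a).
\end{equation}
We fix $E_0\in\Real\cup\{+\infty\}$ and make two assumptions below this energy:
\begin{gather}
\Omega=\{\omega<E_0\}\ \text{is convex, and}\ \omega\ \text{is strictly convex on}
\ \Omega;\label{eq:convex}\\
h_a(\xi_a)\ \text{has no eigenvalue below}\ E_0\ \text{for any}\ a\neq0,1\
\text{and}\ \xi_a\in X_a.\label{eq:nobound}
\end{gather}
The operator $H$ itself may have eigenvalues. Let
\begin{equation}
\Hil_0=\Ran\one_{(-\infty,E_0)}(H_0),\qquad
\Hil=\Ran\one_{(-\infty,E_0)}(H)P_c.
\end{equation}
Our main result is the following.

\begin{thm*}
Suppose that \eqref{eq:omega}, \eqref{eq:short}, \eqref{eq:convex} and
\eqref{eq:nobound} hold. Then the wave operators
$W_\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0}$ exist on $\Hil_0$ and map it
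unitarily onto $\Hil$. In particular, $H$ has no singular continuous spectrum
below $E_0$, and the scattering operator $W_+^*W_-$ is unitary on $\Hil_0$.
\end{thm*}

If $\omega$ is strictly convex everywhere, we can take for $E_0$ the infimum of
the energies of the bound states of proper subsystems. For relativistic particles
we obtain the following; parts (ii) and (iii) have no spectral hypothesis.

\begin{cor*}
Let $H$ be given by \eqref{eq:rel}, with $N\geq2$, $d\geq1$ and bounded
short-range $V_{ij}$.
\begin{enumerate}
\item[(i)] Suppose that no cluster of $k$ particles, $2\leq k<N$, has a bound state at
any value of its momentum. Then at every value of the total momentum the wave
operators map onto the continuous subspace of the reduced Hamiltonian.
\item[(ii)] Suppose that the $V_{ij}$ are $C^1$, and that $x\cdot\nabla V_{ij}$ is bounded
and nonpositive. Then $W_\pm$ are unitary on $L^2(\Real^{dN})$.
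\item[(iii)] Let $d\geq3$ and $E_0<\infty$. There is an $\epsilon>0$, depending only on
$E_0$, $N$, $d$ and the masses, with the following property. If the $V_{ij}$ are
$C^1$, $x\cdot\nabla V_{ij}$ is bounded and
$\partial_{|x|}V_{ij}\leq\epsilon\la x\ra^{-3}$, then $W_\pm$ map $\Hil_0$
unitarily onto $\Ran\one_{(-\infty,E_0)}(H)$.
\end{enumerate}
\end{cor*}

Part (ii) is the relativistic counterpart of Lavine's theorem on repulsive
interactions \cite{Lav}. Part (iii) allows weak attractive tails together with
repulsive cores of any strength.

Our approach comes from Vasy's work \cite{Vasy} on the propagation of
singularities for $\Delta+V$. There the many-body problem is treated as a
hyperbolic one, whose bicharacteristics break at the collision planes $X_a$. One
commutes $H$ with observables that are unchanged by the breaks. If the subsystems
have no bound states, the sign of the Poisson bracket with the \emph{free}
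Hamiltonian then determines the sign of the commutator, once the energy interval
is narrow enough. This principle does not require $\omega$ to be quadratic. As
noted in \cite{Vasy}, however, the estimates of that paper do not give
completeness directly, since they leave open the behavior at the points of the
radial set which lie over the collision planes.

We add two ingredients. The first is the escape function
\begin{equation}\label{eq:Phi-intro}
t\,\omega(\xi)-x\cdot\xi+t\,\omega^*(x/t),
\end{equation}
where $\omega^*$ is the Legendre transform. It is unchanged by the breaks, it is
nonnegative, and it decreases between the breaks. It therefore drives every state
to the outgoing radial set $x/t=\nabla\omega(\xi)$. The second is an estimate at
the radial points over $X_a$. By strict convexity, the conserved quantities $H_a$
and $D_a$ determine the whole velocity near such a point. A state that arrives
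there stays in a narrow cone, in which $H-H_a$ is integrable in time. Completeness
then follows by induction on the dimension.

For $\omega=|\xi|^2/2$, the function \eqref{eq:Phi-intro} is $|x-t\xi|^2/2t$. Its
use in scattering theory goes back to Enss \cite{Enss1, Enss2}, as does the
strategy of testing a state orthogonal to $\Ran W_+$ against outgoing states; see
\cite{Simon} for two-body dispersive operators. Replacing a square by the defect
in Young's inequality is a familiar device in relative entropy methods. The
induction in Section~\ref{sec:energy} is that of Froese and Herbst \cite{FH}, in
the form it takes in \cite[Section~9]{Vasy}. We argue by contradiction with
semiclassical measures in the manner of Burq \cite{Burq}. Finally,
Proposition~\ref{prop:cone} is a maximal velocity bound of a well-known type, cf.\
\cite{APSS}; we prove it by the method of Combes and Thomas \cite{CT}.

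The paper is organized as follows. Section~\ref{sec:indicial} collects the facts
we need about the subsystems, and Section~\ref{sec:bichar} introduces the escape
function. In Section~\ref{sec:energy} we show that the potentials are small on
narrow energy intervals. Sections~\ref{sec:comm} and \ref{sec:radial} contain the
two main estimates. We prove the Theorem in Section~\ref{sec:wave} and the
Corollary in Section~\ref{sec:rel}. The maximal velocity bound is proved in the
Appendix. The hypotheses of the Theorem are in force through
Section~\ref{sec:wave}.

\section{The subsystems and the indicial operators}\label{sec:indicial}
The operators $h_a(\xi_a)$ play the part of the indicial operators of
\cite{Vasy}. For $a\neq0,1$, each of them is itself a Hamiltonian of our type on
the space $X^a$, and $1\leq\dim X^a<n$. Its collision planes are $X_b\cap X^a$,
$b\leq a$, its kinetic energy is $\omega(\xi_a+\cdot)$, and its subsystems are
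the operators $h_b(\xi_a+\eta)$, $\eta\in X_b\cap X^a$. Hence \emph{it satisfies
all the hypotheses of the Theorem, with the same $E_0$, and in addition it has no
eigenvalue below $E_0$}. This is the basis of our inductions.

We give $\Dom$ the graph norm, and take inner products to be antilinear in the
first slot. By \eqref{eq:omega},
\begin{equation}\label{eq:growth}
\la\xi\ra+|\nabla\omega(\xi)|\leq C\la\omega(\xi)\ra,
\end{equation}
so $D$ and $\nabla\omega(D)$ are bounded from $\Dom$ to $L^2$.

\begin{Def}
For an operator $M$ on $L^2(X)$ and $\zeta\in X$, let
$M^\zeta=e^{-i\zeta\cdot x}Me^{i\zeta\cdot x}$. A bounded operator $M$ is
\emph{regular} if $\zeta\mapsto M^\zeta$ is $\Cinf$ in norm.
\end{Def}

\begin{lemma}\label{lemma:regular}
Let $F\in\Cinf_c(\Real\times X_a)$ and $f\in\Cinf_c(\Real)$. Then $F(H_a,D_a)$ is
regular, and $f(h_a(\xi_a))$ is norm continuous in $\xi_a$. If $g\in\Sch(X)$ and
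$u_t=e^{-itH}f(H)g$, then $u_t$ and $xu_t$ are $C^1$ functions of $t$ with values
in $\Dom$.
\end{lemma}

\begin{proof}
By \eqref{eq:omega} and \eqref{eq:growth}, the operators $\omega(\xi+D^a)+V^a$,
$\xi\in X$, have a common domain in $L^2(X^a)$, and depend smoothly on $\xi$ as
bounded maps from this domain to $L^2(X^a)$. Their resolvents are therefore smooth
in $\xi$ as maps into this domain. Locally uniformly in $\xi$, each derivative is
bounded by a polynomial in $\la z\ra/|\im z|$. The Helffer--Sj\"ostrand formula
\cite[Appendix~C]{DG} transfers this smoothness to $\Cinf_c$ functions of these
operators. The fiber of $F(H_a,D_a)^\zeta$ over $\xi_a$ is
\begin{equation*}
F\big(\omega(\xi_a+\zeta+D^a)+V^a,\ \xi_a+\zeta_a\big),
\end{equation*}
and for bounded $\zeta$ only a bounded set of $\xi_a$ contributes. This proves the
first two claims. For $a=1$ the same argument shows that $[x,f(H)]$ is bounded
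from $L^2$ to $\Dom$, with norm controlled by finitely many derivatives of $f$ if
$\supp f$ lies in a fixed compact set. Applying this to
$e^{-it\lambda}f(\lambda)$ gives the last claim.
\end{proof}

The next lemma expresses a function of $H$, modulo compact operators, through the
subsystems.

\begin{lemma}\label{lemma:partition}
There are functions $J_a$, $a\neq1$, with $0\leq J_a\leq1$, having the following
property. If $b\neq0$, if $Q$ is a bounded function of $x^b$ which tends to $0$ as
$|x^b|\to\infty$, and if $f\in\Cinf_c(\Real)$, then
\begin{equation}
Qf(H)-\sum_{a\neq1,\ a\geq b}Qf(H_a)J_a\quad\text{is compact}.
\end{equation}
\end{lemma}

\begin{proof}
For $a\neq1$, let $U_a$ be the set of unit vectors which lie in no $X_b$ with
$b\not\leq a$. These open sets cover the sphere, since a unit vector belongs to
$U_a$ if $X_a$ is the smallest plane containing it. Take a subordinate partition
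of unity, extend it to be homogeneous of degree $0$, and cut it off near the
origin. We get smooth $J_a$ such that $1-\sum J_a$ has compact support and
$|x^b|\geq c|x|$ on $\supp J_a$ whenever $b\not\leq a$.

Let $R$, $R_a$, $R_0$ be the resolvents of $H$, $H_a$, $H_0$ at $z=\pm i$. Then
\begin{equation*}
J_aR-R_aJ_a=(1-R_aV^a)[J_a,R_0](1-VR)-R_aJ_a(V-V^a)R.
\end{equation*}
The commutator $[J_a,R_0]$ is compact, because $(\omega-z)^{-1}$ and $\nabla J_a$
vanish at infinity. The product of $R$, or of $f(H)$, with a bounded function
vanishing at infinity is compact as well, and $J_a(V-V^a)$ is such a function.
Thus $J_aR-R_aJ_a$ is compact. The functions $f\in C_0(\Real)$ for which
$J_af(H)-f(H_a)J_a$ is compact form a closed algebra, so by the Stone--Weierstrass
theorem they are all of $C_0(\Real)$. It remains to note that
$Q(1-\sum J_a)$, and $QJ_a$ for $b\not\leq a$, vanish at infinity.
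\end{proof}

\section{The Hamiltonian and broken bicharacteristics}\label{sec:bichar}
Fix energies $\min\omega<E<E_1<E_0$. The set $B=\{\omega\leq E_1\}$ is compact and
convex, and the energy surface $\{\omega=E\}$ lies in its interior. We use the
truncated Legendre transform
\begin{equation}
G(y)=\max_{k\in B}\,(k\cdot y-\omega(k)),\qquad y\in X.
\end{equation}
It is convex and Lipschitz, and $\nabla G\in B$ almost everywhere. By definition,
\begin{equation}\label{eq:Young}
\omega(\xi)+G(y)-y\cdot\xi\geq0,\qquad \xi\in B,\ y\in X.
\end{equation}
Since $\omega$ is convex on $B$, equality holds if $y=\nabla\omega(\xi)$. If $\xi$
is in the interior of $B$, it holds only then. So, over the energy surface, the
left side of \eqref{eq:Young} vanishes exactly on the \emph{outgoing radial set}
\begin{equation}
\mathcal R_E=\{(y,\xi):\ \omega(\xi)=E,\ y=\nabla\omega(\xi)\}.
\end{equation}
Note that $y\neq0$ on $\mathcal R_E$, because a critical point of $\omega$ in
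$\Omega$ is a global minimum.

\begin{lemma}\label{lemma:G}
For $0<\sigma<1$ there is a smooth convex function $G_\sigma$, all of whose
derivatives of positive order are bounded, such that $k=\nabla G_\sigma$ takes
values in $B$ and
\begin{equation}\label{eq:G-sigma}
|G_\sigma-G|\leq C\sigma,\qquad
G_\sigma(y)-y\cdot k(y)\leq-\omega(k(y))+C\sigma.
\end{equation}
Here $C$ is independent of $\sigma$. Moreover, for $\xi\in B$ and $y\in X$,
\begin{equation}\label{eq:p}
p(y,\xi):=\omega(\xi)+\nabla\omega(\xi)\cdot(k(y)-\xi)-\omega(k(y))\leq0.
\end{equation}
\end{lemma}

\begin{proof}
Let $G_\sigma$ be the convolution of $G$ with a nonnegative mollifier at scale
$\sigma$. Only the last two inequalities need comment. Write $k=k(y)$ and
$z=\nabla\omega(k)$. The convexity of $G_\sigma$ and the case of equality in
\eqref{eq:Young} give
\begin{equation*}
y\cdot k-G_\sigma(y)\geq z\cdot k-G_\sigma(z)\geq z\cdot k-G(z)-C\sigma
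=\omega(k)-C\sigma.
\end{equation*}
Inequality \eqref{eq:p} is the convexity of $\omega$ on $B$.
\end{proof}

The classical meaning of this lemma is as follows; it serves only as a guide to
Section~\ref{sec:comm}. A broken bicharacteristic of energy $E$ satisfies
$\dot x=\nabla\omega(\xi)$, $\dot\xi=0$, except at discrete times at which $x$ lies
in some $X_a$ and $\xi$ jumps, with $\omega(\xi)$ and $\xi_a$ conserved. The
function
\begin{equation}\label{eq:Phi}
\Phi=t\,\omega(\xi)-x\cdot\xi+t\,G_\sigma(x/t)
\end{equation}
does not jump, since $x\cdot\xi=x\cdot\xi_a$ on $X_a$. This is the analogue of
$\pi$-invariance in \cite{Vasy}. Between the breaks,
$\dot\Phi\leq p(x/t,\xi)+C\sigma\leq C\sigma$. Hence
$\limsup\Phi/t\leq C\sigma$. As $\sigma$ is arbitrary, \eqref{eq:Young} shows that
$(x/t,\xi)$ approaches $\mathcal R_E$.

\section{Localization in the energy}\label{sec:energy}
This is the section in which the absence of bound states enters the estimates.
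Let
\begin{equation}
Q_b=\la x^b\ra|V_b(x^b)|,\qquad b\neq0.
\end{equation}
Since $v$ is nonincreasing and integrable, $rv(r)\to0$. So $Q_b$ is bounded and
tends to $0$ as $|x^b|\to\infty$. Write $\Delta(E,\delta)=[E-\delta,E+\delta]$.

\begin{prop}\label{prop:window}
\textup{(i)} If $E_1<E_0$ and $0\neq b\leq a\neq1$, then
\begin{equation}
\lim_{\delta\to0}\ \sup_{E\leq E_1}\ \sup_{\xi_a\in X_a}
\|Q_b\one_{\Delta(E,\delta)}(h_a(\xi_a))\|=0.
\end{equation}
\textup{(ii)} If $E<E_0$ and $b\neq0$, then
$\lim_{\delta\to0}\|Q_b\one_{\Delta(E,\delta)}(H)P_c\|=0$.
\end{prop}

\begin{proof}
We use induction on $n$; for $n=1$, part (i) is empty. Let $\eta>0$.

To prove (i), first fix $E\leq E_1$ and $\xi_a$. Part (ii) holds for
$h_a(\xi_a)$ by the inductive hypothesis, and this operator has no eigenvalue
below $E_0$. Hence there is an $f\in\Cinf_c(\Real)$, equal to $1$ near $E$, with
$\|Q_bf(h_a(\xi_a))\|<\eta$. By Lemma~\ref{lemma:regular} this inequality persists
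for nearby $\xi_a$. So the norm in (i) is less than $\eta$ on a neighborhood of
$(E,\xi_a)$ for all small $\delta$. Since $h_a(\xi_a)\geq c|\xi_a|-C$, for
$\delta\leq1$ that norm vanishes outside a fixed compact set of $(E,\xi_a)$. A
finite covering proves (i).

To prove (ii), use (i) to choose $f\in\Cinf_c(\Real)$, equal to $1$ near $E$, such
that $\|Q_bf(H_a)\|\leq\eta$ whenever $b\leq a\neq1$. By
Lemma~\ref{lemma:partition}, $Q_bf(H)$ is the sum of an operator of norm at most
$C\eta$ and a compact operator $K$; here $C$ is the number of planes. For small
$\delta$ it follows that
\begin{equation*}
\|Q_b\one_{\Delta(E,\delta)}(H)P_c\|\leq
C\eta+\|K\one_{\Delta(E,\delta)}(H)P_c\|.
\end{equation*}
The projections $\one_{\Delta(E,\delta)}(H)P_c$ tend strongly to $0$, so the last
term tends to $0$.
\end{proof}

\section{Commutators}\label{sec:comm}
We now carry the computation of Section~\ref{sec:bichar} over to $H$, keeping
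$E$, $E_1$, $B$ and $G$ as there. For $t\geq1$ put $y=x/t$. Then
$D=-it^{-1}\nabla_y$, so $1/t$ is a semiclassical parameter. We use three standard
facts; see \cite[Chapters~4 and 5]{Zw}. First, the composition formula and the
Calder\'on--Vaillancourt theorem give
\begin{equation}\label{eq:expansion}
it\,[\omega(D),G_\sigma(y)]=\re\big(\nabla\omega(D)\cdot k(y)\big)+O_\sigma(1/t)
\end{equation}
in operator norm, since the remainder involves only derivatives of order at least
$2$ of $\omega$ and $G_\sigma$. Second, by the sharp G\aa rding inequality, the
Weyl quantization of a nonpositive symbol which is bounded with all derivatives is
at most $C/t$. Third, if $t_\nu\to\infty$ and $w_\nu$ is bounded in $L^2$, then
there is a finite positive measure $\mu$ on $X\times X$, a semiclassical measure,
such that along a subsequence
\begin{equation}\label{eq:measure}
\la q(D)w_\nu,\theta(x/t_\nu)w_\nu\ra\to\int\theta(y)q(\xi)\,d\mu
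\end{equation}
for all real $\theta,q\in\Cinf_c(X)$.

For $w\in\Dom$ with $xw\in L^2$, the quantity corresponding to \eqref{eq:Young} is
\begin{equation}
e_t(w)=\la w,(\omega(D)+G(y))w\ra-\re\la yw,Dw\ra.
\end{equation}
Fix a real $\chi\in\Cinf_c(X)$, supported in $B$ and equal to $1$ near
$\{\omega=E\}$. Then $|1-\chi|\la\omega\ra\leq C|\omega-E|$, and hence
\begin{equation}\label{eq:chi}
\|(1-\chi(D))w\|_\Dom\leq C\|(H_0-E)w\|.
\end{equation}

\begin{prop}\label{prop:comm}
There is a constant $C$, depending only on $H$, $E$ and $E_1$, with the following
property. Let $u_t=e^{-itH}f(H)g$, where $f\in\Cinf_c(\Real)$, $g\in\Sch(X)$ and
$\|u_0\|\leq2$. Suppose that
\begin{equation}\label{eq:quasi}
\|(H-E)u_t\|+\sum_{b\neq0}\|Q_bu_t\|\leq\eta\leq1\quad\text{for all}\ t.
\end{equation}
Then
\begin{equation}
\limsup_{t\to\infty}\|yu_t\|\leq C,\qquad
\limsup_{t\to\infty}e_t(u_t)\leq C\eta.
\end{equation}
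\end{prop}

\begin{proof}
We write $u$ for $u_t$. Lemma~\ref{lemma:regular} justifies the differentiations
below. By \eqref{eq:quasi}, $\|(H_0-E)u\|\leq\eta$, so $\|u\|_\Dom\leq C$. From
\begin{equation*}
\frac{d}{dt}(xu)=-iHxu+\nabla\omega(D)u
\end{equation*}
we get $\|xu_t\|\leq\|xu_0\|+Ct$ for $t\geq0$, which is the first claim. We also
get
\begin{equation}\label{eq:dilation}
\frac{d}{dt}\la xu,Du\ra=\la\nabla\omega(D)u,Du\ra
+i\big(\la Hxu,Du\ra-\la D\cdot xu,Hu\ra\big).
\end{equation}
The kinetic energy does not contribute to the last bracket. For the contribution
of $V_b$, write $x=x_b+x^b$. The terms with $x_b$ cancel, since $V_b$ commutes
with $D_b$. This is the step that corresponds to the continuity of $\Phi$ at the
breaks. The terms with $x^b$ are bounded by
\begin{equation*}
2\|x^bV_bu\|\,\|Du\|+n\|V_bu\|\,\|u\|\leq C\|Q_bu\|.
\end{equation*}
So the last bracket in \eqref{eq:dilation} is $O(\eta)$.

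Now consider the expectation of \eqref{eq:Phi},
\begin{equation*}
\Phi(t)=t\la u,Hu\ra-\re\la xu,Du\ra+t\la u,G_\sigma(y)u\ra.
\end{equation*}
The potentials commute with $G_\sigma(y)$, and
$\la u,Hu\ra=\la u,\omega(D)u\ra+O(\eta)$. Therefore \eqref{eq:expansion} and
\eqref{eq:dilation} give
\begin{equation*}
\begin{split}
\Phi'(t)=\la u,\omega(D)u\ra&+\re\la\nabla\omega(D)u,(k(y)-D)u\ra\\
&+\la u,(G_\sigma(y)-y\cdot k(y))u\ra+O(\eta)+O_\sigma(1/t).
\end{split}
\end{equation*}
By \eqref{eq:G-sigma}, it follows that
$\Phi'(t)\leq p_t(u)+C(\eta+\sigma)+C_\sigma/t$, where
\begin{equation*}
p_t(w)=\la w,\omega(D)w\ra+\re\la\nabla\omega(D)w,(k(y)-D)w\ra
-\la w,\omega(k(y))w\ra.
\end{equation*}
Since $k$ takes values in $B$, this quadratic form is bounded on $\Dom$, uniformly
in $t$ and $\sigma$. By \eqref{eq:chi}, $p_t(u)=p_t(\chi(D)u)+O(\eta)$. Up to
$O_\sigma(1/t)$, $p_t(\chi(D)u)$ is the expectation in $u$ of the quantization of
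$\chi(\xi)^2p(y,\xi)$. This symbol is bounded with all derivatives, and it is
nonpositive by \eqref{eq:p}. The sharp G\aa rding inequality yields
\begin{equation*}
\Phi'(t)\leq C(\eta+\sigma)+C_\sigma/t.
\end{equation*}
Thus $\limsup\Phi(t)/t\leq C(\eta+\sigma)$. Since
$\Phi(t)/t=e_t(u_t)+O(\eta+\sigma)$, letting $\sigma\to0$ finishes the proof.
\end{proof}

Combining this estimate with Proposition~\ref{prop:window}, we see that states
with sharply defined energy concentrate at the radial set.

\begin{prop}\label{prop:measure}
Let $E<E_0$, $E\neq\min\omega$. Suppose that $\psi_\nu$, $\nu=1,2,\ldots$, are unit
vectors in $\Ran\one_{\Delta(E,1/\nu)}(H)P_c$. Then $E>\min\omega$. After passing to
a subsequence, there are times $t_\nu\to\infty$ and a probability measure $\mu$,
supported in $\mathcal R_E$, such that $\phi_\nu=e^{-it_\nu H}\psi_\nu$ satisfies
\begin{gather}
\|(H_a-E)\phi_\nu\|\to0\quad\text{for every}\ a,\label{eq:Ha-E}\\
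\la q(D)\phi_\nu,\theta(x/t_\nu)\phi_\nu\ra\to\int\theta(y)q(\xi)\,d\mu
\label{eq:limit}
\end{gather}
for all real $\theta\in\Cinf_c(X)$ and all real bounded $q\in\Cinf(X)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:window}(ii),
$\sup_t\|Q_be^{-itH}\psi_\nu\|\to0$ for every $b\neq0$. This gives
\eqref{eq:Ha-E} for any choice of times. The case $a=0$ shows that
$E\geq\min\omega$, and so $E>\min\omega$.

Choose $f_\nu\in\Cinf_c(\Real;[0,1])$, equal to $1$ on $\Delta(E,1/\nu)$ and
supported in $\Delta(E,2/\nu)$. Choose $g_\nu\in\Sch(X)$ with
$\|g_\nu-\psi_\nu\|\leq1/\nu$. Then $f_\nu(H)g_\nu$ is within $1/\nu$ of
$\psi_\nu$, so its evolution satisfies \eqref{eq:quasi} with $\eta=\eta_\nu\to0$. By
Proposition~\ref{prop:comm} we can pick $t_\nu\geq\nu$ so that
$w_\nu=e^{-it_\nu H}f_\nu(H)g_\nu$ satisfies
\begin{equation}\label{eq:w-nu}
\|(x/t_\nu)w_\nu\|\leq C,\qquad \|(H_0-E)w_\nu\|\to0,\qquad
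\limsup_{\nu\to\infty}e_{t_\nu}(w_\nu)\leq0.
\end{equation}
Let $\mu$ be a semiclassical measure of a subsequence of $w_\nu$. By the first two
statements in \eqref{eq:w-nu}, no mass escapes to infinity. Thus $\mu$ is a
probability measure, it is supported in $\{\omega(\xi)=E\}$, and
$\int|y|^2\,d\mu<\infty$. Since $\|w_\nu-\phi_\nu\|\to0$, \eqref{eq:limit} follows
from \eqref{eq:measure} and \eqref{eq:chi}.

We claim that
\begin{equation*}
e_{t_\nu}(w_\nu)\to\int\big(\omega(\xi)+G(y)-y\cdot\xi\big)\,d\mu.
\end{equation*}
The term with $\omega(D)$ tends to $E$. By \eqref{eq:chi}, we may replace $Dw_\nu$
by $D\chi(D)w_\nu$ in $e_{t_\nu}(w_\nu)$. The vectors $yw_\nu$ and
$yD\chi(D)w_\nu$ are bounded in $L^2$, and $G$ grows at most linearly. So
inserting a smooth cutoff to $|y|\leq\rho$ changes the two remaining terms by
$O(1/\rho)$, uniformly in $\nu$. With the cutoff inserted, \eqref{eq:measure}
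applies, after a uniform approximation of $G$ by smooth functions. This proves the
claim.

The integral is thus nonpositive. By \eqref{eq:Young} its integrand is nonnegative
on $\supp\mu$, and vanishes there only on $\mathcal R_E$.
\end{proof}

\section{Propagation at the radial set}\label{sec:radial}
Let $\min\omega<E<E_0$ and fix $(y^0,\xi^0)\in\mathcal R_E$. Let $X_a$ be the
smallest collision plane containing $y^0$. Since $y^0\neq0$, we have $a\neq1$; the
free case $a=0$ is allowed. We show that states which start near this point evolve
according to $H_a$. The first step is that the joint spectrum of $H_a$ and $D_a$
controls the velocity.

\begin{lemma}\label{lemma:velocity}
For every $\kappa>0$ there is a neighborhood $U$ of $(E,\xi_a^0)$ in
$(-\infty,E_0)\times X_a$ such that
\begin{equation}\label{eq:velocity}
\|(\nabla\omega(D)-y^0)\,\Theta(H_a,D_a)\|\leq\kappa
\end{equation}
for all $\Theta\in\Cinf_c(U;[0,1])$.
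\end{lemma}

\begin{proof}
Suppose that $\omega(\xi)=E$ and $\xi_a=\xi_a^0$. As $y^0\in X_a$, we have
$\omega(\xi)=\omega(\xi^0)+y^0\cdot(\xi-\xi^0)$, and strict convexity forces
$\xi=\xi^0$. By continuity and \eqref{eq:growth}, there is therefore a $C_\kappa$
such that, for all $\xi\in X$,
\begin{equation*}
|\nabla\omega(\xi)-y^0|^2\leq\kappa^2/2+
C_\kappa\big(|\omega(\xi)-E|^2+|\xi_a-\xi_a^0|^2\big).
\end{equation*}
Let $T=\Theta(H_a,D_a)$. As $U$ shrinks, $(D_a-\xi_a^0)T$ and $(H_a-E)T$ tend to
$0$ in norm, uniformly in $\Theta$. So does $V^aT$, by
Proposition~\ref{prop:window}(i). Hence so does $(\omega(D)-E)T$, and
\eqref{eq:velocity} follows.
\end{proof}

To turn this into a statement about all later times, we use the following maximal
velocity bound. It is proved in the Appendix. We fix orthonormal coordinates on
$X$, and write $|x|_\infty$ for the largest absolute value of a coordinate.

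\begin{prop}\label{prop:cone}
There is an absolute constant $C_*$ with the following property. Let $r>0$, let
$K$ and $Z$ be regular, and suppose that $K$ is self-adjoint and
$\|\partial_{\zeta_i}K^\zeta|_{\zeta=0}\|\leq r/C_*$ for all $i$. Then there is a
$C$ such that, for all $t\geq1$ and $s\geq0$,
\begin{equation}
\|\one(|x|_\infty>r(t+s))\,Ze^{-isK}\,\one(|x|_\infty\leq rt/2)\|
\leq C(t+s)^{-2}.
\end{equation}
\end{prop}

\begin{prop}\label{prop:radial}
There are nonnegative functions $\Xi\in\Cinf_c((-\infty,E_0)\times X_a)$ and
$\theta\in\Cinf_c(X)$, with $\Xi(E,\xi^0_a)=\theta(y^0)=1$, such that
\begin{equation}
\lim_{t\to\infty}\ \sup_{s\geq0}
\|(e^{-isH}-e^{-isH_a})\,\Xi(H_a,D_a)\,\theta(x/t)\|=0.
\end{equation}
\end{prop}

\begin{proof}
If $b\not\leq a$, then $y^0\notin X_b$. So we can fix $r>0$ such that
\begin{equation}\label{eq:r}
|y-y^0|_\infty\leq r\ \text{and}\ b\not\leq a\quad\Longrightarrow\quad|y^b|\geq r.
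\end{equation}
We pass to the frame moving with velocity $y^0$. Let
\begin{equation*}
\ell(\lambda,\xi_a)=\lambda-E-y^0\cdot(\xi_a-\xi_a^0),\qquad
L=\ell(H_a,D_a)=H_a-E-y^0\cdot(D-\xi^0).
\end{equation*}
Our aim is to replace $L$ by a bounded operator $K$ which has a small velocity on
the whole of $L^2$.

Fix a real $\beta\in\Cinf_c(\Real)$ with $\beta(s)=s$ near $0$, and put
$\beta_\delta(s)=\delta\beta(s/\delta)$. If we write
$\beta_\delta(s)=\int e^{i\tau s}\hat\beta_\delta(\tau)\,d\tau$, then
$C_\beta=\int|\tau\hat\beta_\delta(\tau)|\,d\tau$ is independent of $\delta$. Given
$\kappa>0$, take $\Theta$ as in Lemma~\ref{lemma:velocity}, equal to $1$ near
$(E,\xi_a^0)$, and let
\begin{equation*}
T=\Theta(H_a,D_a),\qquad K=\beta_\delta(L)T.
\end{equation*}
Both operators are self-adjoint, and they are regular by
Lemma~\ref{lemma:regular}. On $\Dom$ we have
$L^\zeta-L=\omega(D+\zeta)-\omega(D)-y^0\cdot\zeta$. Hence \eqref{eq:velocity} and
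\eqref{eq:omega} give
\begin{equation*}
\|(L^\zeta-L)T\|\leq\kappa|\zeta|+C|\zeta|^2.
\end{equation*}
Since $T$ maps into $\Dom$ and commutes with $L$, Duhamel's formula reads
\begin{equation*}
(e^{i\tau L^\zeta}-e^{i\tau L})T
=i\int_0^\tau e^{i(\tau-s)L^\zeta}(L^\zeta-L)Te^{isL}\,ds.
\end{equation*}
Integrating against $\hat\beta_\delta$, we obtain
\begin{equation*}
\|(\beta_\delta(L^\zeta)-\beta_\delta(L))T\|\leq C_\beta(\kappa|\zeta|+C|\zeta|^2).
\end{equation*}
Now
\begin{equation*}
K^\zeta-K=\beta_\delta(L^\zeta)(T^\zeta-T)+
(\beta_\delta(L^\zeta)-\beta_\delta(L))T,
\end{equation*}
and $\sup|\beta_\delta|=\delta\sup|\beta|$. It follows that
\begin{equation*}
\|\partial_{\zeta_i}K^\zeta|_{\zeta=0}\|\leq C_\Theta\delta+C_\beta\kappa,
\end{equation*}
with $C_\Theta$ independent of $\delta$. We choose first $\kappa$, then $\Theta$,
and then $\delta$, so that the right side is at most $r/C_*$.

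Let $\Xi$ be supported in the neighborhood of $(E,\xi^0_a)$ where $\Theta=1$ and
$\beta_\delta(\ell)=\ell$. Let $\theta$ be supported in $|y-y^0|_\infty\leq r/2$.
With $Z=\Xi(H_a,D_a)$, the joint functional calculus gives
\begin{equation*}
e^{-isH_a}Z=e^{-is(E-y^0\cdot\xi^0)}\,e^{-isy^0\cdot D}\,Ze^{-isK}.
\end{equation*}
The second factor on the right is translation by $sy^0$, and $Z$ and $K$ commute
with translation by $ty^0\in X_a$. So Proposition~\ref{prop:cone} yields
\begin{equation*}
\big\|\one\big(|x-(t+s)y^0|_\infty>r(t+s)\big)\,e^{-isH_a}Z\,\theta(x/t)\big\|
\leq C(t+s)^{-2}.
\end{equation*}
On the complementary region, $|H-H_a|\leq Cv(r(t+s))$ by \eqref{eq:r}. By Duhamel's
formula, the supremum in the statement is at most
\begin{equation*}
C\int_t^\infty\big(v(r\tau)+\tau^{-2}\big)\,d\tau,
\end{equation*}
which tends to $0$ by \eqref{eq:short}.
\end{proof}

\section{The wave operators}\label{sec:wave}
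We can now prove the Theorem. Complex conjugation reverses time and replaces
$\omega(\xi)$ by $\omega(-\xi)$, which preserves the hypotheses. So it suffices to
consider $W_+$. Its existence is a standard application of Cook's method.

\begin{lemma}
The operator $W_+$ exists on $\Hil_0$. It is an isometry, and its range is a closed
subspace of $\Hil$ which reduces $H$ and on which $H$ is absolutely continuous.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of $\xi\in\Omega$ such that $\nabla\omega(\xi)\in X_b$ for
some $b\neq0$. It is closed in $\Omega$. For fixed $b$ and $\xi_b$, the function
$\xi^b\mapsto\omega(\xi_b+\xi^b)$ has at most one critical point in $\Omega$, by
\eqref{eq:convex}. So $\Gamma$ has measure zero, and the functions $u$ with
$\hat u\in\Cinf_c(\Omega\setminus\Gamma)$ are dense in $\Hil_0$. For such $u$,
integration by parts in $\xi^b$ gives a $c>0$ with
$\|\one(|x^b|\leq ct)e^{-itH_0}u\|=O(t^{-2})$. Hence $\|Ve^{-itH_0}u\|$ is
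integrable on $(1,\infty)$, and $W_+u$ exists. The remaining statements follow from
the intertwining property, since $\nabla\omega\neq0$ almost everywhere in $\Omega$.
\end{proof}

\begin{proof}[Proof of the Theorem]
We show that $\Ran W_+=\Hil$ by induction on $n$. The inductive hypothesis has the
following consequence: if $a\neq1$ and $w\in\Ran\one_{(-\infty,E_0)}(H_a)$, then
there is a $w_+\in\Hil_0$ such that
\begin{equation}\label{eq:induct}
\|e^{-isH_a}w-e^{-isH_0}w_+\|\to0\quad\text{as}\ s\to+\infty.
\end{equation}
For $a=0$, the only case that occurs if $n=1$, this is trivial. Otherwise the
Theorem holds for each $h_a(\xi_a)$, and these operators have no eigenvalues below
$E_0$. So \eqref{eq:induct} holds in each fiber, and we integrate over $\xi_a$ by
dominated convergence.

Suppose that $\mathcal N=\Hil\ominus\Ran W_+$ is nonzero. This subspace reduces $H$.
The spectral measures of its elements are continuous and concentrated on
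$(-\infty,E_0)$. Hence the spectrum of $H$ on $\mathcal N$ contains a point
$E<E_0$ with $E\neq\min\omega$. Choose unit vectors $\psi_\nu\in\mathcal N$ with
spectral support in $\Delta(E,1/\nu)$. Let $t_\nu$, $\phi_\nu$ and $\mu$ be given
by Proposition~\ref{prop:measure}; note that $\phi_\nu\in\mathcal N$. Since $\mu$ is
a probability measure, its support contains a point $(y^0,\xi^0)$, and this point
lies in $\mathcal R_E$. Let $a$, $\Xi$ and $\theta$ be associated with it as in
Proposition~\ref{prop:radial}, and put
\begin{equation*}
w_\nu=\Xi(H_a,D_a)\,\theta(x/t_\nu)\phi_\nu.
\end{equation*}

By Proposition~\ref{prop:radial},
$\sup_{s\geq0}\|w_\nu-e^{isH}e^{-isH_a}w_\nu\|\to0$ as $\nu\to\infty$. By
\eqref{eq:induct}, for each $\nu$ the vector $e^{isH}e^{-isH_a}w_\nu$ converges to an
element of $\Ran W_+$ as $s\to+\infty$. So the distance from $w_\nu$ to $\Ran W_+$
tends to $0$, and therefore
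\begin{equation}\label{eq:zero}
\la\phi_\nu,w_\nu\ra\to0.
\end{equation}
On the other hand, $|\Xi(\lambda,\xi_a)-\Xi(E,\xi_a)|\leq C|\lambda-E|$. Together with
\eqref{eq:Ha-E}, this gives $\Xi(H_a,D_a)\phi_\nu-\Xi(E,D_a)\phi_\nu\to0$. Thus, by
\eqref{eq:limit},
\begin{equation*}
\la\phi_\nu,w_\nu\ra\to\int\theta(y)\,\Xi(E,\xi_a)\,d\mu.
\end{equation*}
The integrand is continuous and nonnegative, and it equals $1$ at a point of
$\supp\mu$. So the limit is positive, which contradicts \eqref{eq:zero}.
\end{proof}

\section{Relativistic particles}\label{sec:rel}
For the operator \eqref{eq:rel} we take $X=\Real^{dN}$. The collision planes are
the intersections of the subspaces $\{x_i=x_j\}$, together with $X$ and $\{0\}$.
The function $\omega(\xi)=\sum_j(|\xi_j|^2+m_j^2)^{1/2}$ satisfies
\eqref{eq:omega}, and its Hessian is positive definite everywhere. So only
\eqref{eq:nobound} has to be checked. For this we use the virial theorem in the
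following form.

\begin{lemma}\label{lemma:virial}
Suppose that each $V_b$ is $C^1$ with $x^b\cdot\nabla V_b$ bounded. Let $a\neq0$,
let $\xi_*$ minimize $\omega$ on $\xi_a+X^a$, and let
$\omega_*(\eta)=\omega(\xi_*+\eta)$, $\eta\in X^a$. Then $h_a(\xi_a)$ is unitarily
equivalent to $h=\omega_*(D^a)+V^a$, and every eigenfunction $u$ of $h$ satisfies
\begin{equation}\label{eq:virial}
\la u,D^a\cdot\nabla\omega_*(D^a)u\ra
=\sum_{0\neq b\leq a}\la u,(x^b\cdot\nabla V_b)u\ra.
\end{equation}
\end{lemma}

\begin{proof}
The equivalence is conjugation by $e^{i\xi_*\cdot x^a}$. By \eqref{eq:omega}, $u$
lies in the Sobolev space $H^1(X^a)$, and $h$ defines a bounded form $h(\cdot,\cdot)$
on this space. Let $U_s$ be the unitary group of dilations, normalized so that
$h_s=U_s^*hU_s=\omega_*(e^sD^a)+V^a(e^{-s}x^a)$. If $hu=\lambda u$, then
\begin{equation*}
h_s(u,U_{-s}u)=h(U_su,u)=\lambda\la U_su,u\ra=h(u,U_{-s}u).
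\end{equation*}
Divide the difference of the two ends by $s$ and let $s\to0$. The difference
quotients of $\omega_*(e^s\eta)$ are bounded by $C\la\eta\ra^2$, those of
$V^a(e^{-s}x^a)$ are bounded, and $U_{-s}u\to u$ in $H^1$. So the limit is
\eqref{eq:virial}.
\end{proof}

\begin{proof}[Proof of the Corollary]
(i) The Hamiltonian at fixed total momentum is $h_a(\xi_a)$ for
$X_a=\{x_1=\dots=x_N\}$, and we apply the Theorem to this operator with
$E_0=+\infty$. Each of its proper subsystems is a sum of cluster Hamiltonians at
fixed momenta, acting in different tensor factors. One of the clusters has between
$2$ and $N-1$ particles, so its Hamiltonian has purely continuous spectrum. The
spectral measure of a product vector is then a convolution with a continuous
factor. Hence the sum has no eigenvalues, and \eqref{eq:nobound} holds.

(ii) By strict convexity, $\eta\cdot\nabla\omega_*(\eta)>0$ for $\eta\neq0$. So the
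left side of \eqref{eq:virial} is positive unless $u=0$, while the right side is
nonpositive. Thus neither $H$ nor any subsystem with $a\neq0$ has an eigenvalue. The
Theorem applies with $E_0=+\infty$ and $\Hil=L^2(\Real^{dN})$.

(iii) Let $\epsilon\leq1$. Integrating along rays gives $V_{ij}\geq-\epsilon\geq-1$.
If $h_a(\xi_a)$ has an eigenvalue below $E_0$, then $\omega(\xi_*)<E_0+N^2$, so
$\xi_*$ lies in a compact set which does not depend on the potentials. The Hessian
of $\omega$ is uniformly positive within distance $1$ of this set. By convexity it
follows that
\begin{equation*}
\eta\cdot\nabla\omega_*(\eta)\geq c\min(|\eta|^2,1),
\end{equation*}
with $c>0$ independent of the potentials. If $b\leq a$ corresponds to a pair, then
$\dim X^b=d\geq3$. Apply Hardy's inequality in $x^b$ to the part of $u$ with
$|D^b|\leq1$, and the trivial bound to the rest. This gives
\begin{equation*}
\|\la x^b\ra^{-1}u\|^2\leq C\la u,\min(|D^b|^2,1)u\ra
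\leq C\la u,\min(|D^a|^2,1)u\ra.
\end{equation*}
Since $x\cdot\nabla V_{ij}\leq\epsilon\la x\ra^{-2}$, the right side of
\eqref{eq:virial} is at most $C'\epsilon$ times the left side. For $C'\epsilon<1$ this
forces $u=0$. So neither $H$ nor any subsystem with $a\neq0$ has an eigenvalue below
$E_0$, and the Theorem applies.
\end{proof}

\appendix

\section{The proof of Proposition~\ref{prop:cone}}
The region $|x|_\infty>r(t+s)$ is a union of $2n$ half-spaces. It therefore suffices
to estimate
\begin{equation}\label{eq:half}
\one(q>r(t+s))\,Ze^{-isK}\,\one(q\leq rt/2),
\end{equation}
where $q$ is a coordinate function or its negative. For a regular operator $M$ and
$\zeta\in\Real$, write $M(\zeta)=e^{-i\zeta q}Me^{i\zeta q}$. The norm of each
derivative $M^{(m)}(\zeta)$ is independent of $\zeta$.

Fix a real even $\gamma\in\Sch(\Real)$ whose Fourier transform has compact support
and is constant near $0$, normalized by $\int\gamma=1$. Its moments of positive
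order vanish. We take $C_*=2\|\gamma\|_{L^1}$. Let $\rho=(t+s)^{1/2}\geq1$ and
\begin{equation*}
M_\rho=\int\gamma(\tau)M(\tau/\rho)\,d\tau.
\end{equation*}
Taylor's formula gives $\|M_\rho-M\|\leq C\rho^{-6}$. The operator $K_\rho$ is
self-adjoint. So replacing $Z$ and $K$ by $Z_\rho$ and $K_\rho$ changes
\eqref{eq:half} by at most $C(1+s)\rho^{-6}\leq C(t+s)^{-2}$.

For real $\zeta$ we have
\begin{equation*}
M_\rho^{(m)}(\zeta)=\int\gamma(\tau-\rho\zeta)M^{(m)}(\tau/\rho)\,d\tau.
\end{equation*}
The function $\gamma$ is entire, and its $L^1$ norms on horizontal lines in the strip
$|\im\tau|\leq1$ are bounded. Hence $M_\rho(\zeta)$ extends to an entire function, and
each of its derivatives is bounded in $|\im\zeta|\leq1/\rho$, uniformly in $\rho$.
Moreover, $\|K_\rho'(0)\|\leq\|\gamma\|_{L^1}\|K'(0)\|\leq r/2$. Therefore
\begin{equation*}
\|Z_\rho(i/\rho)\|\leq C,\qquad
\|K_\rho(i/\rho)-K_\rho\|\leq\frac{r}{2\rho}+\frac{C}{\rho^2}.
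\end{equation*}
Since $K_\rho$ is self-adjoint and $s\leq\rho^2$, the entire function
$A(\zeta)=Z_\rho(\zeta)e^{-isK_\rho(\zeta)}$ satisfies
\begin{equation*}
\|A(i/\rho)\|\leq Ce^{rs/(2\rho)}.
\end{equation*}
For compactly supported $f,g\in L^2$, the identity
\begin{equation*}
\la g,A(0)f\ra=\la e^{-i\bar\zeta q}g,A(\zeta)e^{-i\zeta q}f\ra
\end{equation*}
holds for real $\zeta$, and hence for all $\zeta$ by analyticity. Take $\zeta=i/\rho$,
with $f$ supported in $q\leq rt/2$ and $g$ supported in $q\geq r(t+s)$. We obtain
\begin{equation*}
|\la g,A(0)f\ra|\leq Ce^{-r(t+s)/\rho}e^{rs/(2\rho)}e^{rt/(2\rho)}\|f\|\,\|g\|
=Ce^{-r\rho/2}\|f\|\,\|g\|.
\end{equation*}
Since $e^{-r\rho/2}\leq C(t+s)^{-2}$, this proves the proposition.\qed

\end{document}
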